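\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\hf}{\hat f}
\newcommand{\av}{\bar\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\grid}{\mathcal{G}}
\newcommand{\fam}{\mathcal{B}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Continuity of SLE with variable speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let Loewner's equation be driven by a Brownian motion whose speed
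$\kappa(t)$ is a deterministic function of time. It is proved that for
every bounded measurable $\kappa$ the hulls are a.s.\ generated by a
continuous path. The speed may vanish, and it may cross the critical
values $4$ and $8$ on all time scales.

It is also shown that no $L^p$ condition with $p<\infty$ can replace
boundedness: there is a speed that belongs to all these spaces and for
which a.s.\ no such path exists.
\end{abstract}

\section{Introduction}

The hulls of $\mathrm{SLE}_\kappa$ \cite{Sch} are obtained by solving
Loewner's equation with driving function $\sqrt\kappa B_t$. The main
theorem of Rohde and Schramm \cite[Theorem 5.1]{RS} says that for
$\kappa\ne8$ these hulls are a.s.\ generated by a continuous path.
Lawler, Schramm and Werner \cite{LSW} settled the case $\kappa=8$ by
means of the uniform spanning tree, and Ambrosio and Miller \cite{AM}
later gave a proof based on the Gaussian free field. (An approach through
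the backward flow is proposed in the preprint \cite{Pre}.)

We let the speed depend on time, so that the driving function is
\begin{equation}\label{driver}
\xi(t):=\int_0^t\sqrt{\kappa(s)}\,dB_s
\end{equation}
for a deterministic function $\kappa\ge0$. If $\kappa$ is a step function,
one can concatenate ordinary SLE traces. For a general measurable $\kappa$
there is no such reduction. Friz and Shekhar \cite{FS} proved that the
trace exists when $\sup\kappa<2$. The closest work to ours is that of
Margarint, Shekhar and Yuan \cite{MSY}, who treat semimartingale drivers
whose speed is bounded, stays on one side of $8$, and keeps away from $8$.

We show that \emph{for every locally bounded measurable $\kappa$, the chain
driven by \eqref{driver} is a.s.\ generated by a continuous path}
(Theorem~\ref{main}). For example, $\kappa$ may equal $100$ on an
arbitrary measurable set and $0$ elsewhere. Constant speeds, including
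$8$, are a special case, and the proof does not use the earlier results
about them. One might expect the same conclusion whenever \eqref{driver}
makes sense. This is false: \emph{there is a
$\kappa\in\bigcap_{p<\infty}L^p[0,1]$ for which a.s.\ the chain is not
generated by a path} (Theorem~\ref{counter}). Thus the condition
$\kappa\in L^p$ guarantees a trace if and only if $p=\infty$.

The proof in \cite{RS} bounds the derivative of the inverse Loewner map
at height $y$ above $\xi(t)$ by $y^{-1+\eps}$. No such bound holds in our
setting, since $\mathrm{SLE}_8$ has only a logarithmic modulus of
continuity \cite{KMS}. We prove instead that the hyperbolic geodesic from
the tip to $\infty$ never passes through a long narrow channel. The
probabilistic input concerns the flow of real points. A point at distance
$x$ from $\xi(t)$ responds to the average of $\kappa$ over a time of order
$x^2$. One set of supermartingales is available when this average is at
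least $5$, and another when it is at most $7$. The main fact is that the
number of passages between the two regimes has an exponential tail,
however irregular $\kappa$ may be.

Several ingredients are borrowed. The quantity $U$ in \eqref{Udef} comes
from the proof of \cite[Lemma 7.2]{RS}. Following a grid of points under
the forward flow is the method of \cite{MSY,Yuan}. Lemma~\ref{carleson} is
a stopping time construction of a kind familiar from harmonic analysis
\cite[Chapter VIII]{Gar}, and Lemma~\ref{spell} uses the corrector method
of homogenization theory.

Section~\ref{s.def} fixes notation. Section~\ref{s.real} contains the
estimates for real points, and Section~\ref{s.int} transfers them to points
of the half plane. The trace is constructed in Section~\ref{s.cont}, and
the counterexample in Section~\ref{s.unb}. Section~\ref{s.open} lists two
questions that remain.

\section{Definitions and background}\label{s.def}

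\subsection{The Loewner flow}

Let $\partial_tg_t(z)=2/(g_t(z)-\xi(t))$ and $g_0(z)=z$, and let $\tau(z)$
be the lifetime of the solution. Set $H_t:=\{z\in\HH:\tau(z)>t\}$ and
$\hf_t(w):=g_t^{-1}(w+\xi(t))$. The chain is {\bf generated by a path}
$\gamma$ if $\gamma$ is continuous and $H_t$ is the unbounded component of
$\HH\setminus\gamma[0,t]$ for every $t$. We use the following deterministic
criterion.

\begin{theorem}[{\cite[Theorem 4.1]{RS}}]\label{crit}
If $\xi$ is continuous, and $\gamma(t):=\lim_{y\searrow0}\hf_t(iy)$ exists
for all $t$ and is continuous, then the chain is generated by $\gamma$.
\end{theorem}

Put $\rho_t(w):=|\hf_t'(w)|\Im w$. The length of the image of a path under
$\hf_t$ is the integral of $\rho_t$ with respect to hyperbolic length. By
Koebe's theorems \cite[\S1.3]{Pom}, $\rho_t(w)$ is comparable to the distance
from $\hf_t(w)$ to $\partial H_t$, and $\log\rho_t$ is Lipschitz in the
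hyperbolic metric, with absolute constants.

For $z\in\HH$ and $t<\tau(z)$ write
\[
Z_t:=g_t(z)-\xi(t),\quad Y_t:=\Im Z_t,\quad \theta_t:=\arg Z_t,\quad
S_t:=\sin\theta_t,\quad \Upsilon_t:=\rho_t(Z_t).
\]
Loewner's equation gives
\begin{equation}\label{YU}
\partial_t\log Y_t=-2|Z_t|^{-2},\qquad
\partial_t\log\Upsilon_t=2S_t^2\,\partial_t\log Y_t .
\end{equation}
With $\xi^*(t):=\sup_{[0,t]}|\xi|$, it also gives
\begin{equation}\label{crude}
|Z_t|\le|z|+2\xi^*(t)+2\sqrt t,\qquad
|\hf_t(w)|\le|w|+\xi^*(t)+2\sqrt t ,
\end{equation}
where the first bound holds for real $z$ as well.

\subsection{Conventions}

Until the end of Section~\ref{s.cont} we assume that
$0\le\kappa\le\kappa^*$, and that $\kappa:\R\to\R$ vanishes outside a
bounded subset of $[0,\infty)$. Positive constants $c,C$, and those implied
by $\asymp$, depend only on $\kappa^*$ unless we indicate otherwise. Set
\[
A(t):=\int_0^t\kappa,\qquad \av(t,r):=\frac1r\int_t^{t+r}\kappa .
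\]
We often use the Gaussian bound $\PP[\xi^*(t)\ge x]\le2e^{-x^2/(2A(t))}$.

This class of drivers is preserved by the reflection $\xi\mapsto-\xi$ and
by Brownian scaling. If $\sigma$ is a finite stopping time, then given the
past, $\xi(\sigma+\cdot)-\xi(\sigma)$ belongs to the class and has speed
$\kappa(\sigma+\cdot)$. We call its chain the chain {\bf restarted} at
$\sigma$. All our estimates are uniform over the class, so they can be
applied conditionally at stopping times.

\subsection{Pairs of real points}

For $0<x<b$ and $t<\tau(x)$ let
\[
X_t:=g_t(x)-\xi(t),\quad X_t':=g_t(b)-\xi(t),\quad u:=X/X',\quad v:=1-u .
\]
We say that $X$ {\bf dies} at time $\tau(x)$. The difference $X'-X$
decreases in time. So does
\begin{equation}\label{Udef}
U_t(x,b):=\frac{g_t(b)-g_t(x)}{g_t'(b)},\qquad\text{since}\qquad
\partial_t\log U_t=-\frac{2uv}{X^2}.
\end{equation}
Note that $U_0=b-x$ and that $U_t(x,b)$ is decreasing in $x$. The next
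lemma says that the geodesic from $x$ to $\infty$ in $H_t$ follows the
graph of $U_t(x,\cdot)$.

\begin{lemma}\label{graph}
Let $t<\tau(x)$ and $F(w):=\hf_t(X_t+w)$. The function $U(b):=U_t(x,b)$ is
$5$-Lipschitz on $(x,\infty)$. If $y>0$, $b=F(y)$ and $|w-iy|\le y/2$, then
$F(w)$ is at bounded hyperbolic distance from $b+iU(b)$, and
$y|F'(w)|\asymp U(b)$.
\end{lemma}

\begin{proof}
By reflection, $F$ is univalent on $\CC\setminus(-\infty,0]$. It maps
$(0,\infty)$ increasingly onto $(x,\infty)$, and $U(F(y))=yF'(y)$. Hence
$|U'|=|1+yF''/F'|\le5$ by Bieberbach's inequality. The distortion theorem
gives $y|F'(w)|\asymp U(b)$ and $|F(w)-b|\le CU(b)$. The Schwarz lemma gives
$\Im F(w)\ge|F'(w)|\Im w$.
\end{proof}

\section{Boundary points}\label{s.real}

The goals of this section are Corollary~\ref{Ubound}, which says that $U$
seldom becomes small, and Lemma~\ref{descent}, which describes the times at
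which $X$ can be very small.

\subsection{Density and lifetime}

We begin with the observation that the measure $x\,dx$ is excessive for
every speed. Its proof reverses time, and so relies on $\kappa$ being
deterministic.

\begin{lemma}\label{excessive}
For every $t$ and every Borel function $\phi\ge0$,
\[
\int_0^\infty\E\bigl[\phi(X_t);\,t<\tau(x)\bigr]\,x\,dx
\le\int_0^\infty\phi(y)\,y\,dy .
\]
\end{lemma}

\begin{proof}
The process $\hat\xi(s):=\xi(t)-\xi(t-s)$ is a martingale in its own
filtration. Solve $d\hat X=-2\hat X^{-1}ds+d\hat\xi$, $\hat X_0=y$, until
$\hat X$ hits $0$. Let
$J_s:=\partial_y\hat X_s=\exp\int_0^s2\hat X^{-2}$. Then
$d(\hat XJ)=J\,d\hat\xi$, so that
$\E[\hat X_tJ_t;\ \hat X>0\text{ on }[0,t]]\le y$. The map
$y\mapsto\hat X_t$ is the inverse of $x\mapsto X_t$, and the lemma follows
from the substitution $x=\hat X_t$.
\end{proof}

\begin{lemma}\label{kill}
If $\av(0,T)\ge4.5$ and $x\le L\sqrt T$, then $\PP[\tau(x)\le T]\ge c(L)>0$.
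\end{lemma}

\begin{proof}
By scaling, take $T=1$. Let $t$ maximize $A(s)-4.25\,s$ over $s\in[0,1]$.
Then $A(t)\ge1/4$, and $A(t)-A(s)\ge4.25\,(t-s)$ for $s\le t$. For
$y\in(0,1)$ set
\[
\mu(s):=\frac1{y^2+2A(t)-2A(s)},\qquad
M_s:=\exp\Bigl(-\mu(s)X_s^2-\int_s^t(4+\kappa)\,\mu\Bigr).
\]
(For constant speed this is the usual Laplace transform of a squared Bessel
process.) Since $d(X^2)=(4+\kappa)\,ds-2X\,d\xi$ and $\mu'=2\kappa\mu^2$,
It\^o's formula shows that $M$, stopped at $t\wedge\tau(x)$, is a
martingale with values in $[0,1]$. Moreover,
\[
\int_0^t\kappa\mu\le\tfrac12\log(1+2\kappa^*y^{-2}),\qquad
\int_0^t4\mu\le\tfrac8{17}\log(1+8.5\,y^{-2}).
\]
Therefore
\[
c\,e^{-2x^2}y^{33/17}\le M_0\le
\PP[\tau(x)\le1]+\E\bigl[e^{-X_t^2/y^2};\,t<\tau(x)\bigr].
\]
Integrate against $x\,dx$ over $[L,L+1]$. As $\tau(x)$ increases with $x$,
Lemma~\ref{excessive} gives
$c(L)\,y^{33/17}\le(L+1)\,\PP[\tau(L)\le1]+y^2/2$. Now take $y$ small.
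\end{proof}

\begin{lemma}\label{hit}
Let $x=1$, and suppose that $A(t_1)=a\in(0,1]$ for some $t_1\le L$. Let
$\tau'$ be the first time in $[0,t_1]$ at which $|\xi|=1/2$, and put
$\tau':=\tau(1)$ if there is none. Then
$\PP[\tau'\ne\tau(1)]\le2e^{-1/(8a)}$, and for every interval
$I\subset[0,\infty)$,
\[
\PP\bigl[\exists\,t\in I:\ t<\tau',\ X_t^2\le|I|\bigr]\le C(L)\,a^{-1/2}|I| .
\]
\end{lemma}

\begin{proof}
The first claim is the Gaussian bound. On $[0,t_1]$ write
$\xi=\beta+NA/\sqrt a$, where $N:=\xi(t_1)/\sqrt a$ is standard normal and
independent of $\beta$. Given $\beta$, the values of $N$ for which
$\tau'>t_1$ form an interval. For these values $X\ge1/2$ on $[0,t_1]$, and
\[
-\partial_NX_{t_1}=a^{-1/2}\int_0^{t_1}
\exp\Bigl(-\int_s^{t_1}2X^{-2}\Bigr)\,dA(s)\ge e^{-8L}\sqrt a .
\]
So on $\{\tau'>t_1\}$ the law of $X_{t_1}$ is at most
$C(L)a^{-1/2}\,y\,dy$. By Lemma~\ref{excessive},
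\[
\PP[s<\tau',\ X_s\le y]\le C(L)\,a^{-1/2}y^2
\]
for $s\ge t_1$. For $s<t_1$ this holds because $X_s\ge1/2$ before $\tau'$.
Let $s$ be the left endpoint of $I$. The event in the lemma implies $s<\tau'$
and $X_s\le|I|^{1/2}+\sup_I|\xi-\xi(s)|$. This supremum is independent of
the past and has second moment at most $C|I|$.
\end{proof}

\subsection{Averages of the speed}

Regard $(t,r)$ as a point of the hyperbolic upper half plane. To a dyadic
interval $Q=[t,t+r)$ attach the point $p_Q:=(t,r)$.

\begin{lemma}\label{carleson}
Let $0<\kappa_1<\kappa_2$. There is a subset $\Gamma$ of the half plane
with the following properties, in which constants may depend on
$\kappa_1,\kappa_2$.

{\rm(i)} Every path from $\{\av\le\kappa_1\}$ to $\{\av\ge\kappa_2\}$ comes
within distance $C$ of $\Gamma$.

{\rm(ii)} Let $\fam_L$ be the family of dyadic $Q$ such that $p_Q$ is within
distance $L$ of $\Gamma$. For every dyadic $I$, the members of $\fam_L$
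contained in $I$ have total length at most $C(L)|I|$. The points that lie in
at least $m$ of them form a set of measure at most $C(L)e^{-c(L)m}|I|$.
\end{lemma}

\begin{proof}
Let $J$ be the middle third of $[\kappa_1,\kappa_2]$. Given a dyadic $Q$,
take the smallest dyadic $Q'\supset Q$ on which the average of $\kappa$ is
not in $J$. Color $Q$ red if this average is above $J$, and blue if it is
below. As $\kappa$ has bounded support, $Q'$ exists and all sufficiently
long intervals are blue. Call $Q$ a switch if its color differs from that
of its parent. Doob's upcrossing inequality, applied to the dyadic
martingale of $\kappa$, shows that the switches inside $I$ have total
length at most $C|I|$. Let $\Gamma$ be the union, over all switches $Q$, of
the boundaries in the half plane of the squares $Q\times(0,|Q|]$.

Give $Q\times(|Q|/2,|Q|]$ the color of $Q$. A path that avoids $\Gamma$
cannot change color. Since $\kappa$ is bounded, an interval with average at
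least $\kappa_2$ contains a red interval of comparable length, and one with
average at most $\kappa_1$ contains a blue one. This gives (i).

The Euclidean length of $\Gamma$ in the closed square over a dyadic $I$ is
at most $C|I|$, because the boundaries of larger squares do not enter its
interior. For $Q\in\fam_L$, the ball of radius $L+1$ about $p_Q$ contains a
part of $\Gamma$ of Euclidean length at least $c(L)|Q|$. These balls have
bounded overlap, and those with $Q\subset I$ lie in two such squares of
side at most $C(L)|I|$. This proves the first claim of (ii). Consequently,
at most half of the points of $I$ lie in more than $2C(L)$ members inside
$I$. Iterating this inside the members gives the second claim.
\end{proof}

For a small $\eps>0$, to be fixed in Lemma~\ref{spell}, define the
{\bf local speed}
\[
k(t,x):=\int_0^\infty\kappa(t+\eps x^2s)\,e^{-s}\,ds
=\int_0^\infty\av(t,\eps x^2s)\,s\,e^{-s}\,ds .
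\]
It satisfies
\begin{equation}\label{keq}
\eps x^2\,\partial_tk=k-\kappa(t),\qquad |x\,\partial_xk|+|x^2\partial_x^2k|\le C,
\end{equation}
with $C$ independent of $\eps$. Once $\eps$ is fixed, the second formula for
$k$ shows that
\begin{equation}\label{kav}
\av(t,r)\ge k(t,x)-0.1\quad\text{and}\quad\av(t,r')\le k(t,x)+0.1
\quad\text{for some }r,r'\asymp x^2 .
\end{equation}

\subsection{Fast and slow spells}

Put $k_t:=k(t,X_t)$, and divide the life of $X$ into alternating
{\bf spells}. A {\bf slow} spell lasts until $k_t=7$, and a {\bf fast} spell
lasts until $k_t=5$, unless $X$ dies first. The first spell is fast if
$k_0\ge7$, and slow otherwise. Thus every fast spell starts with $k\ge7$.
Set $\alpha:=1/10$ and $\Lambda:=Xv^{-10}$.

\begin{lemma}\label{spell}
If $\eps=\eps(\kappa^*)$ is small enough, the following hold for a spell
starting at time $\sigma$, conditionally on the past.

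{\rm(i)} Let $\eta\in(0,1]$, and let $\sigma'\ge\sigma$ be the first time at
which $v\ge\eta$ or the spell ends. Then
$\E\int_\sigma^{\sigma'}uvX^{-2}\,dt\le C\eta^\alpha$.

{\rm(ii)} A fast spell lasts longer than $e^{3m}X_\sigma^2$ with probability
at most $Ce^{-cm}$.

{\rm(iii)} In a slow spell, the probability that $\Lambda$ falls to
$e^{-m}\Lambda_\sigma$ before $u<1/3$ is at most $Ce^{-cm}$.
\end{lemma}

\begin{proof}
Write $ds=dt/X^2$ and $d\beta=d\xi/X$, with $s=0$ at time $\sigma$. Then
\[
d\log X=(2-\kappa/2)\,ds-d\beta,\qquad du=uv\,(2+2u-\kappa u)\,ds-uv\,d\beta .
\]
For each function $\Phi$ and weight $w$ below, we get
$d\Phi=D(u,\kappa)\,ds+O(w)\,d\beta$.
\[
\begin{array}{c|c|l}
\Phi&w&D(u,\kappa)\\ \hline
u^\alpha&u^\alpha v&\alpha w\,\bigl((2-\kappa/2)(1+u)+\alpha\kappa v/2\bigr)\\
\log X&1&2-\kappa/2\\
v^\alpha&uv^\alpha&\alpha w\,\bigl(-2-(2-\kappa/2)u+\alpha\kappa u/2\bigr)\\
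-\alpha\log\Lambda&1&-2u-(2-\kappa/2)(u^2+\alpha)
\end{array}
\]
We have $D\le-w/100$ in the first two rows if $\kappa\ge5$, in the third if
$\kappa\le7$, and in the fourth if $\kappa\le7$ and $u\ge1/3$.

In each row $D$ is affine in $\kappa$, and $G(u):=\partial_\kappa D$ is $w$
times a polynomial. Hence $G=O(w)$ and $dG=O(w)\,ds+O(w)\,d\beta$. By
\eqref{keq} and It\^o's formula, which applies although $k$ is only
Lipschitz in $t$,
\[
d(\eps k_t)=(k_t-\kappa)\,ds+O(\eps)\,ds+O(\eps)\,d\beta .
\]
So $\tilde\Phi:=\Phi+\eps k_tG$ satisfies
\[
d\tilde\Phi=\bigl(D(u,k_t)+O(\eps w)\bigr)\,ds+O(w)\,d\beta .
\]
Fix $\eps$ so that the term $O(\eps w)$ is at most $w/200$.

For (i), use the first row in a fast spell and the third in a slow one. In
both cases $uv\le w$, and $\tilde\Phi$ stays in an interval of length
$C\eta^\alpha$ while $v\le\eta$. Optional stopping gives (i).

In the second and fourth rows, $\exp(c(\tilde\Phi+s/400))$ is a
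supermartingale for small $c$, as long as the stated conditions hold with
$k_t$ in place of $\kappa$. This gives (iii). It also shows that
$X\le X_\sigma e^{m-s/400}$ throughout a fast spell, except with probability
$Ce^{-cm}$. Since $dt=X^2ds$, (ii) follows.
\end{proof}

\begin{proposition}\label{count}
The probability that there are more than $m$ spells is at most $Ce^{-cm}$.
\end{proposition}

\begin{proof}
It suffices to find constants $m_0$ and $p>0$ such that, from the start of
any fast spell, the conditional probability of at most $m_0$ further spells
is at least $p/4$. Restart and rescale, so that $X_0=1$ and $k(0,1)\ge7$.
By \eqref{kav} there is a $T\asymp1$ with $\av(0,T)\ge6.9$. By
Lemma~\ref{kill}, $X$ dies by time $T$ with probability at least a constant
$p$. Apply Lemma~\ref{hit} with a constant $a$ so small that
$\PP[\tau'\ne\tau(1)]\le p/4$. By \eqref{crude} there is a constant $C_0$
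such that $X$ reaches $C_0$ by time $T$ with probability at most $p/4$.
Stop at $\tau'\wedge T$, or earlier if $X=C_0$. By Markov's inequality, it
remains to bound the expected number of spells completed before we stop.

During such a spell $k_t$ crosses $[5,7]$. Use \eqref{kav} and
Lemma~\ref{carleson} with $\kappa_1=5.1$ and $\kappa_2=6.9$. For a suitable
constant $L$, the point $(t,X_t^2)$ comes within distance $L$ of $p_Q$ for
some $Q\in\fam_L$ during the spell. Call this a visit to $Q$. The intervals
that can be visited lie in $[-C,C]$, so their total length is at most $C$.
By Lemma~\ref{hit}, $Q$ is visited with probability at most $C|Q|$.

Let $s_1$ be the first visit to $Q$, and let $s_{j+1}$ be the first visit
after two changes of spell following $s_j$. By \eqref{keq}, with
conditional probability at least $1/2$ the local speed varies by less than
$1$ on $[s_j,s_j+c|Q|]$. In that case $s_{j+1}\ge s_j+c|Q|$. All visits to
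$Q$ occur in a time interval of length $C|Q|$. So, given that $Q$ is
visited, the expected number of spells that visit it is at most $C$.
Summing over $Q$ completes the proof.
\end{proof}

\begin{corollary}\label{Ubound}
Let $0<x<b$ and $\eta\in(0,1]$. Let $T_\eta$ be the first time at which
$v\ge\eta$ or $X$ dies. Then
\[
\E\log\frac{U_0}{U_{T_\eta}}\le C\eta^\alpha,\qquad
\PP\Bigl[\inf_{t<\tau(x)}U_t\le e^{-m}U_0\Bigr]\le Ce^{-cm},
\]
where $U_{\tau(x)}$ is understood as a left limit.
\end{corollary}

\begin{proof}
For the first bound, use \eqref{Udef} and sum Lemma~\ref{spell}(i) over the
spells, whose expected number is bounded. Taking $\eta=1$, we see that after
any stopping time, $\log U$ decreases by a further $2C$ with conditional
probability at most $1/2$. This gives the second bound.
\end{proof}

An event depending on a large integer $n$ holds {\bf with overwhelming
probability} (w.o.p.) if it fails with probability at most $Ce^{-cn^2}$.
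Call a pair $(t,x)$ a {\bf trap} if $\av(t,r)\ge4.6$ for at least $n^4$
powers of two $r\in[x^2,e^{2n^4}x^2]$. The next lemma says that a long
descent in a fast spell ends in a trap.

\begin{lemma}\label{descent}
Suppose that a fast spell starts at time $0$ with $X_0=1$. W.o.p.,
$(t,X_t)$ is a trap for every $t<\tau(1)$ in the closure of the spell such
that $X_t\le e^{-n^4}$.
\end{lemma}

\begin{proof}
Let $I=[0,2^j)$, where $e^{3n^2}<2^j\le2e^{3n^2}$. W.o.p.\ the spell ends
within $I$, by Lemma~\ref{spell}(ii). By \eqref{kav} we may apply
Lemma~\ref{hit} with $a=n^{-2}$ and $t_1\le C$, and w.o.p.\ $\tau'=\tau(1)$.

Let $t$ be as in the statement, and let $r\in[X_t^2,e^{2n^4}X_t^2]$ be a
power of two. There are at least $2n^4$ such $r$, and they are at most $1$.
Let $s$ be the last time in $[0,t]$ with $X_s^2=r$, and put
$s_0:=\max\{s,t-r\}$. As long as $s_i\le t$, use \eqref{kav} to choose
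$s_{i+1}$ so that $s_{i+1}-s_i\asymp X_{s_i}^2$ and $\kappa$ has average at
least $4.9$ on $[s_i,s_{i+1}]$. On $[s_0,t]$ the function $X^2$ is at most
$r$ and is bounded away from $0$. So the procedure stops, and it yields an
interval containing $t$, of length comparable to $r$, with average at least
$4.9$.

Apply Lemma~\ref{carleson} with $\kappa_1=4.6$, $\kappa_2=4.9$ and a large
constant $L$. If $\av(t,r)<4.6$, then by part (i) the dyadic interval of
length $r$ containing $t$ belongs to $\fam_L$. Hence, if $(t,X_t)$ is not a
trap, $t$ lies in at least $n^4$ members of $\fam_L$ inside $I$ of length
at least $X_t^2$. In particular, $t\in Q$ and $X_t^2\le|Q|$ for a member
$Q$ that has exactly $n^4-1$ larger members inside $I$ containing it. Such
intervals $Q$ are disjoint, and their total length is at most
$Ce^{-cn^4}|I|$. By Lemma~\ref{hit}, the probability of this event with
$t<\tau'$ is at most $Cn\,e^{3n^2-cn^4}$.
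\end{proof}

\section{Interior points}\label{s.int}

For a large integer $n$ and a small absolute constant $c_0$, let
\[
\grid_n:=\bigl\{z\in c_02^{-n}(\Z+i\Z):\ \Im z\ge2^{-n-1},\ |z|\le2^n\bigr\}.
\]
For $z\in\grid_n$, let $T=T_n(z)$ be the minimum of $1$, $\tau(z)$, and the
first time at which $\Upsilon_t=2^{-n-2}$. By Koebe's theorems, $c_0$ can be
chosen so that the following holds.
\begin{equation}\label{grid}
\parbox{0.84\textwidth}{If $t<1$, $\rho_t(w)\ge2^{-n}$ and
$|\hf_t(w)|\le2^{n-1}$, then some $z\in\grid_n$ satisfies $t<T_n(z)$ and
$|Z_t-w|\le\Im w/100$.}
\end{equation}

Fix $z\in\grid_n$. We cut $[0,T)$ into {\bf periods}, in each of which $z$
moves together with a pair of real points. Let $\delta:=10^{-3}$ and
$\sigma_0:=0$. Given $\sigma_i<T$, put
$\Sigma(t):=\int_{\sigma_i}^tY|Z|^{-3}$. Let $\sigma_{i+1}$ be the first time
$t$ at which $t=T$, or $\Sigma(t)=2\delta$, or
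\[
\max\{\Sigma(t),|\theta_t-\theta_{\sigma_i}|\}\ge\delta
\quad\text{and}\quad S_t\ge e^{-n^2}.
\]
If $\sigma_i=T$, put $\sigma_{i+1}:=T$. By continuity,
$|\theta_t-\theta_{\sigma_i}|\le2\delta$ throughout the period
$[\sigma_i,\sigma_{i+1})$.

Suppose that $\theta_{\sigma_i}\le\pi/2$; otherwise everything that follows
is to be reflected in the imaginary axis. The {\bf markers} of the period
are the real points $X<X'$ that start at time $\sigma_i$ from $\Re Z+Y$ and
$\Re Z+2Y$. For $a:=(X-\Re Z)/Y$, Loewner's equation gives
\[
\partial_t\arctan a=\frac{2Y}{X|Z|^2},
\]
and likewise for $X'$. During the period $\Re Z\ge-Y/10$. So $a\ge1$ and
$X\ge|Z|/2$, and $\arctan a$ increases by at most $8\delta$. Thus the markers
stay alive throughout the period, and
\begin{equation}\label{mark}
\frac{X-\Re Z}Y\in[1,1.1],\qquad\frac{X'-\Re Z}Y\in[2,2.1].
\end{equation}
In particular, throughout the period,
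\begin{equation}\label{comp}
X\asymp X'\asymp|Z|,\qquad u\ge1/3,\qquad v\asymp S,\qquad
-\partial_t\log U\asymp\partial_t\Sigma .
\end{equation}

\begin{lemma}\label{periods}
Let $z\in\grid_n$. W.o.p.\ there are at most $n^2$ periods, and each of them
has the following properties. Here $\sigma$ is its starting time,
$r:=|Z_\sigma|$, the markers start from $x<x'$, and $U$ and $\tau(x)$ refer to
the chain restarted at $\sigma$.

{\rm(i)} $S_\sigma\ge e^{-n^2}$.

{\rm(ii)} $U_t(x,x')\ge e^{-n^2}U_0(x,x')$ for all $t<\tau(x)$.

{\rm(iii)} $T-\sigma\le e^{n^9}r^2$, and $|\xi-\xi(\sigma)|\le e^{n^9}r$ on
$[\sigma,T]$.

{\rm(iv)} If $j\ge n^5$ is an integer, $b\in[x',n]$, and
$U_t(x,b)\le2^{-j}r$ for some $t<\tau(x)$, then
$\rho_\sigma(b+i2^{-j}r)\le Cj^{-2}$.
\end{lemma}

\begin{proof}
\emph{The number of periods.} Let $\eta$ be a small constant, and suppose
that $\sigma_i<T$. If $v<\eta$ throughout this period, then $\theta<\delta$
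there, so the period can end before $T$ only if $\Sigma$ reaches $\delta$.
By \eqref{comp} and Corollary~\ref{Ubound}, this has conditional probability
at most $C\eta^\alpha\le1/2$. So with probability at least $1/2$, either
$\sigma_{i+1}=T$, or there is a first time $s$ in the period with $v\ge\eta$.

At that time $S_s\ge c\eta$. For a small constant $c_1$, with conditional
probability at least $1/2$ we have $|Z-Z_s|\le\delta Y_s/10$ on
$[s,s+c_1Y_s^2]$. Then at most one period begins in $(s,s+c_1Y_s^2]$, and by
\eqref{YU} the value of $\log\Upsilon$ drops there by at least a positive
constant. Hence, with conditional probability at least $1/4$, either
$\sigma_{i+2}=T$ or
$\Upsilon_{\sigma_{i+2}}\le e^{-c}\Upsilon_{\sigma_i}$. The total drop of
$\log\Upsilon$ before $T$ is at most $Cn$. By Azuma's inequality, w.o.p.\
there are at most $n^2$ periods. From now on, union bounds are taken over
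the first $n^2$ periods.

\emph{Properties {\rm(i)} and {\rm(ii)}.} We have $S_0\ge2^{-2n-1}$. If (i)
fails for a later period, then in the preceding period $\Sigma$ grew from
$\delta$ to $2\delta$ while $v\le Ce^{-n^2}$. The first bound of
Corollary~\ref{Ubound} excludes this w.o.p. The second bound gives (ii).

\emph{Property {\rm(iv)}.} Condition on the past at $\sigma$. We may assume
(i) and $\xi^*(\sigma)\le n$. Put $y:=2^{-j}r$, and consider the points
$b\in y\Z\cap[x',n+1]$ with $\rho_\sigma(b+iy)\ge j^{-2}$. The disks of radius
$y/2$ about the points $b+iy$ are disjoint. By Koebe's theorem and
\eqref{crude}, their images under $\hf_\sigma$ contain disks of radius
$j^{-2}/8$ within distance $Cn$ of $0$. So there are at most $Cn^2j^4$ such
points $b$. For each of them $U_0(x,b)\ge x'-x\ge e^{-n^2}r$. By
Corollary~\ref{Ubound}, $U(x,b)$ falls to $6y$ with probability at most
$C(2^{-j}e^{n^2})^c$. Summing over $b$ and $j\ge n^5$, we see that w.o.p.\
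this never happens. For general $b$, pass to the next point of $y\Z$, using
the Lipschitz properties of $U$ and $\log\rho_\sigma$.

\emph{Property {\rm(iii)}.} We first show that $z$ does not stay long in a
trap. Let $t$ be a stopping time, and on $\{t<T\}$ let $h\asymp|Z_t|$ be
determined by the past. We claim that w.o.p.
\begin{equation}\label{trapped}
\text{if $(t,h)$ is a trap, then }T-t\le e^{2n^4}h^2 .
\end{equation}
Among the scales in the definition of a trap choose
$\ell_0<\dots<\ell_{n^3}$ with $\ell_{j+1}\ge n^4\ell_j$. The average of
$\kappa$ on $I_j:=[t+\ell_j,t+\ell_{j+1}]$ is at least $4.5$. At the left
endpoint of $I_j$, start a real point at distance $|I_j|^{1/2}$ from $\xi$.
Put it on the side of the current markers, or on the right if $T$ has
passed. By Lemma~\ref{kill}, it dies in $I_j$ with conditional probability
at least $c$. So w.o.p.\ this happens for more than $n^2$ values of $j$.

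Suppose that $T>t+\ell_{n^3}$. By \eqref{crude} and the Gaussian bound,
w.o.p.\ $|Z_{t+\ell_j}|\le Cn\sqrt{\ell_j}$ for every $j$. The current marker
$X$ then lies between $\xi$ and the point started at time $t+\ell_j$.
Whenever that point dies in $I_j$, so does the marker, and the current
period must end in $I_j$. This gives more than $n^2$ periods, and
\eqref{trapped} follows.

Let $0=t_0<t_1<\cdots$ be the times before $T$ at which either a period or a
spell of the current marker $X$ begins. By Proposition~\ref{count}, w.o.p.\
there are at most $n^4$ of them. Let $\Lambda$ be computed from the current
markers. Since $\Lambda\asymp|Z|S^{-10}$, it changes by a bounded factor when
the markers are replaced. The interval $[t_j,t_{j+1}]$ is an initial part of
one spell of one marker $X$. W.o.p., the following holds for every $j$.
\begin{itemize}
\item If the spell is slow, then
$\Lambda_{t_{j+1}}\ge ce^{-n^2}\Lambda_{t_j}$, by Lemma~\ref{spell}(iii).
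\item If it is fast and $X_{t_{j+1}}>e^{-n^4}X_{t_j}$, then
$\Lambda_{t_{j+1}}\ge ce^{-11n^4}\Lambda_{t_j}$. Indeed,
$\Lambda\asymp X^{11}(X'-X)^{-10}$, and $X'-X$ decreases.
\item Otherwise $(t_{j+1},X_{t_{j+1}})$ is a trap, by Lemma~\ref{descent}.
(After rescaling, the powers of two are multiplied by a common factor, which
does not affect the proof of \eqref{trapped}.) Hence
$T-t_{j+1}\le Ce^{2n^4}\Lambda_{t_{j+1}}^2$.
\end{itemize}
Since $T\le1$ and $\Lambda_0\ge2^{-n-1}$, induction gives
$T-t_j\le e^{23(j+1)n^4}\Lambda_{t_j}^2$. By (i), we have
$\Lambda_\sigma\le Ce^{10n^2}r$. This proves the first part of (iii). The
second part follows from the Gaussian bound.
\end{proof}

\section{Continuity}\label{s.cont}

\begin{theorem}[Continuity]\label{main}
Let $\kappa:[0,\infty)\to[0,\infty)$ be measurable and locally bounded, and
let $\xi$ be given by \eqref{driver}. Almost surely, $\hf_t(iy)$ converges
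as $y\searrow0$, locally uniformly in $t$, and the chain is generated by
the limiting path.
\end{theorem}

By conditioning, the theorem also holds for a random locally bounded speed
that is independent of $B$.

We may assume that $\kappa$ is bounded and has bounded support. By scaling,
it is enough to consider $t<1$. Since $\grid_n$ has at most $C16^n$ points,
a.s.\ the conclusions of Lemma~\ref{periods} hold for all large $n$ and all
$z\in\grid_n$. We work on this event, and the rest of the argument is
deterministic.

\begin{lemma}\label{small}
$\sup_{t<1}\rho_t(iy)\to0$ as $y\searrow0$.
\end{lemma}

\begin{proof}
Fix a large $n$, and suppose that $\rho_t(iy)\ge2^{-n}$ with $y\le1$. By
\eqref{grid}, some $z\in\grid_n$ has $t<T$, $S_t\ge1/2$ and $Y_t\le2y$. Let
$\sigma$ be the start of the last period of $z$. If $t\le\sigma$, then
$Y_t\ge Y_\sigma$. Otherwise $S\ge1/4$ throughout the last period, and
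\eqref{YU} gives
$Y_t\ge Y_\sigma(\Upsilon_t/\Upsilon_\sigma)^8\ge2^{-16(n+1)}Y_\sigma$. As
$\grid_n$ is finite, $y$ is bounded below independently of $t$.
\end{proof}

\begin{proposition}\label{channel}
The following holds for all large $n$. Let $t<1$ and $0<y_1<y_2\le1$.
Suppose that $\rho_t(iy_1)\ge2^{-n}$, and that $\rho_t(iy)\le2^{1-n}$ for
$y\in[y_1,y_2]$. Then
\[
|\hf_t(iy_1)-\hf_t(iy_2)|\le n^{-2}.
\]
\end{proposition}

No bound on $y_2/y_1$ is assumed. The idea is that each period contributes
one piece of the geodesic, and by Lemma~\ref{graph} this piece is a graph
over the real line. We join its ends by a path that runs above the graph
and has a short image.

\begin{proof}
Apply \eqref{grid} to $w=iy_1$ to get $z\in\grid_n$. Let
$\sigma_0<\dots<\sigma_l$ be the starting times of its periods in $[0,t]$, and
redefine $\sigma_{l+1}:=t$. Put $r_i:=|Z_{\sigma_i}|$ and $R:=e^{n^{10}}$. Since
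$Rr_0\ge1$ and $r_{l+1}\le2y_1$, the interval $[y_1,y_2]$ is covered by
$[y_1,2Ry_1]$ and those intervals $[Rr_{i+1},Rr_i]$, $0\le i\le l$, that are
nonempty. The first interval contributes length at most $Cn^{10}2^{-n}$,
and there are at most $n^2$ others. So it suffices to prove that
\begin{equation}\label{goal}
|\hf_t(iy')-\hf_t(iy'')|\le Cn^{-5}\quad\text{whenever}\quad
[y',y'']\subset[y_1,y_2]\cap[Rr_{i+1},Rr_i].
\end{equation}

Write $\sigma:=\sigma_i$, $\sigma':=\sigma_{i+1}$ and $\rho:=\rho_\sigma$. By
symmetry, assume that the markers of this period start from $0<x<x'$. Let
$F$ and $U$ be as in Lemma~\ref{graph}, for the point $x$ and the chain
restarted at $\sigma$ and run until $\sigma'$. Put $p(b):=b+iU(b)$.

Let $y\in[y',y'']$. By Lemma~\ref{periods}(iii) and \eqref{comp}, the map
$g_{\sigma'}\circ\hf_t-\xi(\sigma')-X_{\sigma'}$ moves each point of the disk
$\{|w-iy|\le y/2\}$ by at most $y/100$. Following this map by
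$\hf_\sigma\circ F$ gives $\hf_t$. Hence Lemma~\ref{graph} yields, for
$b=F(y)$,
\begin{equation}\label{thin}
\rho(p(b))\le C2^{-n},\qquad|\hf_t(iy)-\hf_\sigma(p(b))|\le C2^{-n}.
\end{equation}
Let $[b',b'']:=F([y',y''])$. We have $b'\ge x'$, because
$y'\ge X'_{\sigma'}-X_{\sigma'}$. Real points to the right of $\xi$ move to the
right, so
\[
b''\le y''+X_{\sigma'}+|\xi(\sigma')-\xi(\sigma)|
\le\min\{2Rr_i,\ 2+2\xi^*(1)\}.
\]
Put $\Delta:=b''-b'$ and $h:=\max\{\Delta,U(b'),U(b'')\}$, and note that
$h\le b''$. With $m:=\lfloor n^{1/3}\rfloor$, we claim that
\begin{equation}\label{above}
\rho(b+iy)\le C2^{-m}\qquad\text{if }b\in[b',b'']\text{ and }U(b)/6\le y\le h .
\end{equation}

Suppose first that $y>\Delta$. Then $h=U(b^*)$ for an endpoint $b^*$ of
$[b',b'']$, and $y\le h\le U(b)+5\Delta\le11y$. So $b+iy$ is at bounded
hyperbolic distance from $p(b^*)$, and \eqref{thin} applies.

Now suppose that $y\le\Delta$. Let $b_0:=\min\{b,b''-y/2\}$ and
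$w:=b_0+y/5+iy/10$. It suffices to show that $\rho(w)<2^{-m}$. If this fails,
then \eqref{crude} and \eqref{grid} give a point $\tilde z\in\grid_m$ with
$\sigma<T_m(\tilde z)$ whose position at time $\sigma$ is within $y/1000$ of
$w$. Its argument is then less than $\pi/4$, so its current markers are on
the right. By \eqref{mark}, their positions $\tilde x<\tilde b$ at time
$\sigma$ satisfy
\[
\tilde x,\tilde b\in[b_0,b_0+y/2]\subset[b',b''],\qquad
\tilde b-\tilde x\ge y/12 .
\]
Since $\tilde x>x$, these markers are alive at time $\sigma'$. Apply
Lemma~\ref{periods}(ii) to $\tilde z$, with $m$ in place of $n$. By
\eqref{Udef}, the quantity $U$ of this pair decreases by a factor of at most
$e^{m^2}$ between $\sigma$ and $\sigma'$. Replacing $\tilde x$ by $x$ only
increases $U$. Together with the Lipschitz bound, this gives
\[
e^{-m^2}y/12\le U(\tilde b)\le U(b)+5y\le11y .
\]
So $p(\tilde b)$ is within hyperbolic distance $m^2+C$ of $w$, and
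$\rho(p(\tilde b))\ge e^{-Cm^2}$. For large $n$ this contradicts
\eqref{thin}. The claim \eqref{above} is proved.

Join $p(b')$ to $p(b'')$ by the polygonal path through $b'+ih$ and $b''+ih$.
Since $U\le6h$ on $[b',b'']$, the bound \eqref{above} holds along the whole
path. The horizontal segment and the parts of the vertical segments above
height $2^{-n^5}r_i$ have total hyperbolic length at most $Cn^{10}$. On the
remaining parts we use Lemma~\ref{periods}(iv). The image of the path under
$\hf_\sigma$ therefore has length at most
\[
Cn^{10}2^{-m}+C\sum_{j\ge n^5}j^{-2}\le Cn^{-5}.
\]
With \eqref{thin}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $N$ be large. By Lemma~\ref{small}, there is a $y_N\in(0,1]$ such that
$\rho_t(iy)<2^{-N}$ for all $y\le y_N$ and $t<1$. Fix $t<1$. For $n>N$, let
$y_n$ be the least $y\in(0,y_N]$ with $\rho_t(iy)\ge2^{-n}$, and put
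$y_n:=y_N$ if there is none. Then $y_n\searrow0$, and
Proposition~\ref{channel} applies to $[y_n,y]$ for every
$y\in(y_n,y_{n-1}]$. Hence
\[
|\hf_t(iy)-\hf_t(iy_N)|\le2\sum_{n>N}n^{-2}\le2/N\qquad(0<y\le y_N).
\]
So $\hf_t(iy)$ converges uniformly in $t<1$, and the limit is continuous.
Theorem~\ref{crit} completes the proof.
\end{proof}

\section{Unbounded speed}\label{s.unb}

\begin{theorem}\label{counter}
There is a deterministic nonnegative
$\kappa\in\bigcap_{p<\infty}L^p[0,1]$ such that, almost surely, the chain
driven by \eqref{driver} is not generated by a path on any interval
$[0,t_0]$ with $t_0>0$.
\end{theorem}

The obstruction is provided by the following standard observation.

\begin{lemma}\label{angle}
Suppose that $\tau(z)<\infty$, that $\inf_{t<\tau(z)}\Upsilon_t>0$, and that
the chain is generated by a path $\gamma$ on $[0,\tau(z)]$. Then $\theta_t$
converges as $t\nearrow\tau(z)$.
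\end{lemma}

\begin{proof}
The point $z$ is at positive distance from $\gamma[0,\tau(z)]$. The number
$\theta_t/\pi$ is the probability that planar Brownian motion from $z$ leaves
$H_t$ through the part of the boundary that $g_t$ maps to the left of
$\xi(t)$. Let $s<t<\tau(z)$. A Brownian path that leaves $H_s$ without
touching $\gamma[s,t]$ leaves $H_t$ at the same moment and on the same side.
By Beurling's estimate, the remaining paths have probability tending to $0$
with the diameter of $\gamma[s,t]$.
\end{proof}

We shall make $\xi$ pass under a point $z$ infinitely often while
$\Upsilon_t$ stays bounded below. The passages occur at very high speed, and
so hardly affect $z$. Between them there are pauses, during which $Y_t$
decreases. The lengths of the pauses are tuned so that $Y_t$ stays only
moderately below the current scale. This keeps the required speeds small
enough for $L^p$.

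In this section constants are absolute, $n\ge n_0$ is large, and $\lesssim$
denotes an inequality up to a fixed power of $n$.

\subsection{The construction}

Put
\[
d_n:=n^82^{-n},\qquad w_n:=2^{-0.8n},\qquad a_n:=2^{-0.45n},\qquad
\kappa_n:=\exp(n^{9/5}).
\]
Let $r\in[d_n/n^2,d_n]$. An {\bf ideal trial} consists of a uniform point
$x\in[-w_n,w_n]$ and an independent standard Brownian path $\beta$ on
$[0,r^2]$. It succeeds if $\beta$ visits $x$. Otherwise it has the cost
\[
\tfrac12\log\bigl(1+d_n^2/(x-\beta(r^2))^2\bigr).
\]
The probability of success is comparable to $r/w_n$. If a success is given
cost $0$, the first two moments of the cost are comparable to $d_n/w_n$.
Let $\zeta_n$ be the total cost of independent trials up to the first
success. Then $\E\zeta_n\asymp d_n/r$ and $\E\zeta_n^2\le C(d_n/r)^2$. Since
$\E\zeta_n$ is continuous in $r$, we can choose $r=r_n$ so that
\begin{equation}\label{tune}
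\E\zeta_n=\log(1/r_n)+(n+1)^{5/3}-n^{5/3}.
\end{equation}
Then $r_n\asymp d_n/n$ and $\E\zeta_n^2\le Cn^2$. Take the $\zeta_n$
independent. Since $\sum n^2/n^{10/3}<\infty$, the H\'ajek--R\'enyi inequality
shows that for large $n_0$, with probability at least $3/4$,
\begin{equation}\label{lln}
\Bigl|\sum_{j=n_0}^n(\zeta_j-\E\zeta_j)\Bigr|\le n^{5/3}/4
\qquad\text{for all }n\ge n_0 .
\end{equation}

An {\bf $n$-block} of size $1$ is a time interval made of $2^n$ consecutive
{\bf cells}. Each cell consists of three parts, in this order:
\begin{itemize}
\item a {\bf gap}, on which $\kappa=\kappa_n$ and $\int\kappa=2^{-n}-r_n^2$;
\item an $(n+1)$-block of size $r_n$;
\item a {\bf pause} of duration $d_n^2/4$, on which $\kappa=0$.
\end{itemize}
A block of size $s$ is obtained by multiplying all durations by $s^2$. Since
$2^nr_n^2\lesssim2^{-n}$, the recursion for the durations has a unique bounded
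solution. The nested blocks shrink to a null set, on which we put
$\kappa=0$. An $n$-block of size $1$ has duration $\lesssim2^{-n}$, and
$\int\kappa=1$ on it. On an $n_0$-block, for every $p\in[1,\infty)$,
\[
\int\kappa^p\le\sum_{n\ge n_0}\kappa_n^{p-1}\prod_{j=n_0}^{n-1}2^jr_j^2<\infty,
\]
because the product is at most $e^{-cn^2}$ for large $n$.

\subsection{Following one point}

Run the chain on an $n_0$-block of size $1$, and let
$z:=i\exp(-n_0^{5/3})$. From now on $X:=\Re Z$. Say that {\bf stage $n$}
begins properly if it begins at the start of a cell of an $n$-block of
some size $s$, at least a fraction $n^{-3}$ of the cells of this block
remain, and
\[
|X|\le a_ns,\qquad V_n:=\log(s/Y)\in[n^{5/3}/2,\ 2n^{5/3}].
\]
Stage $n_0$ begins at time $0$. Stage $n+1$ begins at the first subsequent
start of a cell of an $(n+1)$-block at which $|X|\le a_{n+1}r_ns$.

\begin{lemma}\label{stage}
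Suppose that stage $n$ begins properly. It can be coupled with ideal
trials, independent of the past, so that the following holds when
$\zeta_n\le n^{5/3}$, outside an event of conditional probability at most
$Cn^{-2}$. Stage $n+1$ begins inside the same $n$-block, with at least a
fraction $n^{-3}$ of the cells of its own block remaining. During stage $n$,
$\log Y$ decreases by $\zeta_n+O(2^{-n/20})$ and $\log\Upsilon$ decreases by at
most $2^{-n}$. Moreover, $S$ takes the value $1$ and also a value below
$1/2$.
\end{lemma}

\begin{proof}
Rescale so that $s=1$, and write $d,w,r$ for $d_n,w_n,r_n$. We have
$dX=2X|Z|^{-2}dt-d\xi$, and the drift has the sign of $X$. Call
$\int2|X||Z|^{-2}dt$ the push, and $\int2|Z|^{-2}dt$ the loss. The loss is
the decrease of $\log Y$.

For the $j$th cell of the stage, let $x_j$ be the value of $X$ at its start,
minus the increment of $\xi$ over its gap. Given the past, $x_j$ is Gaussian
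with variance comparable to $2^{-n}$. Call the cell a trial if $|x_j|\le w$.
Put $N:=\lceil nw/r\rceil\lesssim2^{0.2n}$. We stop as soon as one of the
following happens: stage $n+1$ begins; $N$ trials are completed; the block
ends; the push reaches $2^{-n/2}$; or $Y$ falls to $\exp(-4n^{5/3})$. All
estimates below concern the time before we stop.

We may assume that $\xi$ oscillates by at most $n(\int_I\kappa)^{1/2}$ on each
interval $I$ that is a cell, an $(n+1)$-block, or a cell of an
$(n+1)$-block, since this holds w.o.p. Let $R_j$ be the value of $X$ at the
start of the stage, minus the increment of $\xi$ up to the start of the
$j$th cell. This is a Gaussian random walk with step variance $2^{-n}$. At
the start of the $j$th cell, $|X-R_j|\le2^{-n/2}$.

\emph{Gaps.} The gaps of the $n$-block have total duration at most
$1/\kappa_n$. By the lower bound on $Y$, they contribute at most
$\exp(-n^{5/3})$ to the push, to the loss, and to the decrease of
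$\log\Upsilon$.

\emph{Cells that are not trials.} After its gap, such a cell lasts at most
$d^2$, and $|X|\ge|x_j|/2$ during this time. So it contributes push at most
$4d^2/|x_j|$ and loss at most $8d^2/x_j^2$. The cells with $|x_j|>a_n$ give
total push $\lesssim2^{-0.55n}$ and total loss $\lesssim2^{-0.1n}$.

A cell with $w<|x_j|\le a_n$ has $|R_j|\le2a_n$. The expected number of $j$
with $|R_j|\le2a_n$ is at most $Ca_n2^n$. The conditional density of $x_j$ is
at most $C2^{n/2}$. So the sum of $d^2/x_j^2$ over these cells has expectation
at most
\[
Ca_n2^{3n/2}d^2/w\lesssim2^{-0.15n}.
\]
Except with exponentially small probability, this sum is at most
$2^{-0.1n}$. Then these cells too give push $\lesssim2^{-0.55n}$ and loss
$\lesssim2^{-0.1n}$.

\emph{There are enough trials.} For a standard Gaussian random walk started
at $x$, the first positive time in $[-1,1]$ exceeds $t$ with probability at
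most $C(1+|x|)/\sqrt t$. Summing truncated means, the probability of fewer
than $q$ visits by time $t$ is at most $C(q+|x|)/\sqrt t$. Hence, except with
probability $Cn^{-2}$, at least $n^{-4}2^{n/2}$ of the remaining cells have
$|R_j|\le2^{-n/2}$. Each of them is a trial with conditional probability at
least $cw2^{n/2}$. Since $N\asymp n^{-6}w2^n$, the probability that we stop
because the block ends is at most $Cn^{-2}$.

\emph{The coupling.} By the oscillation bound, a trial starts with
$|X|\le2n2^{-n/2}$. Given such a start, and given that the cell is a trial,
the law of $x_j$ is within total variation distance
$Cnw2^{n/2}\lesssim2^{-0.3n}$ of the uniform law on $[-w,w]$. The increments
of $\xi$ over the following $(n+1)$-block, parameterized by their variance,
form an independent Brownian path $\beta$ on $[0,r^2]$. So the first $N$
trials can be coupled to agree with independent ideal trials, except with
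probability $\lesssim2^{-0.1n}$.

One of these ideal trials succeeds, except with probability $e^{-cn}$. Call
an ideal trial doubtful if $x$ is within $n^{-3}r$ of $\beta[0,r^2]$ but is not
in $\beta[0,(1-n^{-3})r^2]$. This has probability at most $Cn^{-3}r/w$. So we
may assume that none of the first $N$ is doubtful, at a price of $Cn^{-2}$.
We may also assume that the first $n$ ideal trials fail, and that their
points $x$ do not all have the same sign.

\emph{Failed trials.} The $(n+1)$-block lasts $\lesssim2^{-n}r^2$, and
$|x-\beta|\ge n^{-3}r$ on it. So $|X|\ge n^{-3}r/2$ there, the push is
$\lesssim2^{-n}r$, the loss is $\lesssim2^{-n}$, and stage $n+1$ does not begin.
During the pause $Z^2$ increases by $d^2$. The push in the pause is therefore
at most $d$. The loss in the pause is
$\frac12\log(1+d^2/X^2)+O(Y^2/X^2)$, where $X,Y$ are taken at its start. So
the loss in a failed trial differs from its ideal cost by $\lesssim2^{-n}$. The
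total push of the failed trials is $\lesssim2^{-0.8n}$.

\emph{The first success.} In this $(n+1)$-block, $|X|\ge a_{n+1}r/2$ until
stage $n+1$ begins, by the oscillation bound. Up to that time, the push in
this block is $\lesssim2^{-0.55n}r$, which is much smaller than $a_{n+1}r$,
and the loss is $\lesssim2^{-0.1n}$. But $x-\beta$ vanishes before variance
$(1-n^{-3})r^2$ has elapsed. So stage $n+1$ begins by then.

Altogether the push stays below $2^{-n/2}$, and the total loss is
$\zeta_n+O(2^{-n/20})$. In particular, $Y$ stays above $\exp(-4n^{5/3})$. So we
do stop at the beginning of stage $n+1$. Outside the gaps of the $n$-block
we had $|X|\ge4^{-n}$, and hence $S\le4^n\exp(-n^{5/3}/2)$. By \eqref{YU}, this
gives the bound on $\log\Upsilon$. Finally, $X$ changes sign between two of
the first $n$ trials, and $S=1$ at that moment.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
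Apply Lemma~\ref{stage} successively. By \eqref{tune}, its conclusion gives
\[
V_{n+1}-(n+1)^{5/3}=V_n-n^{5/3}+\zeta_n-\E\zeta_n+O(2^{-n/20}).
\]
On the event \eqref{lln} we have $\zeta_n\le n^{5/3}$, and this recursion keeps
$V_n$ in the required range. So if $n_0$ is large, all stages begin properly
and satisfy the lemma with probability at least $1/2$. Their starting times
then increase to a finite limit, which is $\tau(z)$ because $Y\to0$. Moreover,
$\Upsilon$ stays bounded below and $\theta_t$ does not converge.

Now put an $n_0$-block, of the appropriate size, on each of the intervals
$[2^{-j},2^{1-j}]$, $j\ge1$. The resulting $\kappa$ lies in every
$L^p[0,1]$ with $p<\infty$. The events just described, for the chains restarted
at the times $2^{-j}$, are independent. So a.s.\ infinitely many of them
occur. Let $z_j$ be the point used in the $j$th block. In the original
chain, the point $\hf_{2^{-j}}(z_j)$ has the same $\theta$ after time $2^{-j}$,
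and its $\Upsilon$ differs by a constant factor. Lemma~\ref{angle} completes
the proof.
\end{proof}

\section{Open problems}\label{s.open}

Theorems~\ref{main} and~\ref{counter} settle the existence of the trace on
the scale of $L^p$ spaces. They do not locate the borderline on finer scales.

\begin{problem}
For which increasing functions $\phi$ does
$\int_0^1\phi(\kappa(t))\,dt<\infty$ imply that the chain is a.s.\ generated by
a path on $[0,1]$? Is exponential integrability sufficient?
\end{problem}

The estimates behind Proposition~\ref{channel} are uniform over all speeds
bounded by $\kappa^*$, but Lemma~\ref{small} gives no rate.

\begin{problem}
Describe the modulus of continuity of the trace in terms of the averages
$\av(t,r)$.
\end{problem}

\begin{thebibliography}{99}

\bibitem{AM} V.~Ambrosio and J.~Miller,
\emph{A continuous proof of the existence of the $\mathrm{SLE}_8$ curve},
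arXiv:2203.13805.

\bibitem{FS} P.~K.~Friz and A.~Shekhar,
\emph{On the existence of SLE trace: finite energy drivers and non-constant
$\kappa$}, Probab. Theory Related Fields 169 (2017); arXiv:1511.02670.

\bibitem{Gar} J.~B.~Garnett, \emph{Bounded Analytic Functions},
Academic Press, 1981.

\bibitem{KMS} K.~Kavvadias, J.~Miller and L.~Schoug,
\emph{Regularity of the $\mathrm{SLE}_4$ uniformizing map and the
$\mathrm{SLE}_8$ trace}, arXiv:2107.03365.

\bibitem{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner,
\emph{Conformal invariance of planar loop-erased random walks and uniform
spanning trees}, Ann. Probab. 32 (2004), 939--995.

\bibitem{MSY} V.~Margarint, A.~Shekhar and Y.~Yuan,
\emph{On Loewner chains driven by semimartingales and complex Bessel-type
SDEs}, arXiv:2106.15429.

\bibitem{Pre} \emph{On regularity of $\mathrm{SLE}_8$ curves}, preprint,
arXiv:0705.1273.

\bibitem{Pom} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps},
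Springer, 1992.

\bibitem{RS} S.~Rohde and O.~Schramm, \emph{Basic properties of SLE},
Ann. of Math. 161 (2005), 883--924.

\bibitem{Sch} O.~Schramm,
\emph{Scaling limits of loop-erased random walks and uniform spanning trees},
Israel J. Math. 118 (2000), 221--288.

\bibitem{Yuan} Y.~Yuan, \emph{Refined regularity of SLE}, arXiv:2109.12992.

\end{thebibliography}
\end{document}
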